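\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bfG}{\mathbf G}
\newcommand{\bfT}{\mathbf T}
\newcommand{\bfS}{\mathbf S}
\newcommand{\bfA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[The discriminant bounds the characters]{The discriminant bounds the
characters of compact open subgroups and of cuspidal representations
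in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible character of a compact open subgroup of a
reductive group over a non-Archimedean local field is bounded by $c\,|D|^{-1}$,
where $D$ is the Weyl discriminant. The constant $c$ is explicit and depends only
on the root system. The field may have any characteristic.

Together with the compact induction theorem, this shows that one power of the
discriminant bounds all unitary cuspidal characters of the group at once.

It also shows that a matrix in $\SL_n(\Z)$, $n\ge3$, has trace
$O_\varepsilon((\dim\pi)^\varepsilon)$ in all finite-dimensional irreducible unitary
representations $\pi$ if its eigenvalues are distinct. We prove that this fails
for all other matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field, with no restriction on its
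characteristic or on its residue characteristic. Let $\bfG$ be a connected
reductive group over $F$, let $G=\bfG(F)$, and let $Z$ be the center of $G$.
We write $W$ for the absolute Weyl group and $N$ for the number of positive
absolute roots.

\subsection{The Weyl discriminant}
Our bounds are stated in the following terms.
\begin{itemize}
\item $D$ is the conjugation invariant regular function on $\bfG$ whose
restriction to a maximal torus is $\prod_\alpha(1-\alpha)$. The product is over
all absolute roots.
\item $G^{rss}$ is the set of $x\in G$ with $D(x)\ne0$. Such an $x$ is semisimple
and lies in exactly one maximal torus, which is defined over $F$. We write $T_x$
for the group of its $F$-points.
\item An element $x\in G^{rss}$ is \emph{bounded} if $|\alpha(x)|=1$ for all roots
$\alpha$ of this torus. In that case $\val D(x)\ge0$.
\item An open subgroup $J<G$ is \emph{bounded} if $J/(J\cap Z)$ is compact.
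All compact open subgroups are bounded.
\end{itemize}

\subsection{Main results}
We write $\chi_\tau$ for the character of a representation $\tau$.

\begin{introtheorem}[\S\ref{ssec:idea}]\label{thm:compact}
Let $J<G$ be a bounded open subgroup and let $\tau$ be an irreducible unitary
representation of $J$. Then for every $x\in J\cap G^{rss}$ we have
$$|\chi_\tau(x)|\le 3^N|W|\cdot|D(x)|^{-1}.$$
\end{introtheorem}

The constant does not depend on $\tau$, $J$, $x$ or $F$. For example, the theorem
applies with one constant to all irreducible characters of all the groups
$\GL_n(\Z/p^m)$ and $\GL_n(\F_q[t]/t^m)$ with a given $n$. No classification of
these characters is known.

We call an irreducible cuspidal representation of $G$ \emph{compactly induced} if
it is compactly induced from a bounded open subgroup containing $Z$.

\begin{introtheorem}[\S\ref{ssec:idea}]\label{thm:cusp}
There are $C,\kappa>0$, depending only on $G$, such that for any
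\begin{itemize}
\item compactly induced irreducible unitary cuspidal representation $\rho$ of $G$,
and
\item $x\in G^{rss}$,
\end{itemize}
we have
$$|\chi_\rho(x)|\le C\,|D(x)|^{-\kappa}.$$
\end{introtheorem}

\begin{remark*}
All irreducible cuspidal representations of $\GL_n(F)$ are compactly induced
\cite{BK}. For a general $\bfG$ the same statement is a recent theorem of
Weissman, see \cite{Con} and also \cite{Typ}. With this input,
Theorem~\ref{thm:cusp} covers every unitary cuspidal character. Our proofs do not
use these results.
\end{remark*}

Since the constant in Theorem~\ref{thm:compact} is the same at all places, the
local bounds can be multiplied. Write $\disc(\gamma)$ for the discriminant of the
characteristic polynomial of a matrix $\gamma$.

\begin{introtheorem}[\S\ref{sec:arith}]\label{thm:arith}
Let $n\ge3$ and $\gamma\in\SL_n(\Z)$. Let $\pi$ range over the finite-dimensional
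irreducible unitary representations of $\SL_n(\Z)$, and put $d=\dim\pi+2$.
\begin{enumerate}
\item If $\disc(\gamma)\ne0$, then for all $\pi$ we have
$$|\tr\pi(\gamma)|\le|\disc(\gamma)|\cdot d^{\,c_n/\log\log d},$$
where $c_n$ depends only on $n$.
\item If $\disc(\gamma)\ne0$, then there is $c>0$ such that
$|\tr\pi(\gamma)|\ge d^{\,c/\log\log d}$ along a sequence of $\pi$ with
$d\to\infty$.
\item If $\disc(\gamma)=0$, then $|\tr\pi(\gamma)|\ge\frac16\, d^{1/(2n-2)}$ along a
sequence of $\pi$ with $d\to\infty$.
\end{enumerate}
\end{introtheorem}

We prove part (1) for the congruence quotients of every simply connected Chevalley
group over a global field, see Proposition~\ref{prop:global}.

\subsection{Background and motivation}
Harish-Chandra \cite{HC70} estimated cuspidal characters in characteristic zero on
the way to his integrability theorem. Aizenbud, Gourevitch, Kazhdan and Sayag
\cite{AGKSa} extended his main estimate to $\GL_n$ over any non-Archimedean local
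field. They bound $\chi_\rho$ by the orbital integral of the absolute value of a
matrix coefficient of $\rho$, times a logarithmic factor. This led to the
integrability of the cuspidal characters of $\GL_n$ \cite{AAGKS} and to a version
of the estimate for tempered representations \cite{AGKSb}. For other integrability
results in positive characteristic see \cite{CGH,Tsa}.

These estimates depend on $\rho$. To use the trace formula in families one needs to
control this dependence. Kim, Shin and Templier \cite{KST} conjectured, for
$p$-adic groups, that $\chi_\rho(x)$ is negligible compared with the formal degree
of $\rho$ as the latter grows. They proved it for tame cuspidal representations.
Theorem~\ref{thm:cusp} says that $\chi_\rho(x)$ does not grow at all.

For reductive groups over finite fields, a bound at regular semisimple elements in
terms of the root system follows from Deligne--Lusztig theory \cite{DL}.
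Theorem~\ref{thm:compact} extends it to all quotients of the ring of integers.

Levit, Slutsky and Vigdorovich \cite{LSV} proved that $\tr\pi(\gamma)/\dim\pi\to0$
for non-central elements $\gamma$ of $\SL_n(\Z)$ and of many other higher rank
lattices. Their argument gives no rate. Theorem~\ref{thm:arith} gives the optimal
rate at the regular semisimple elements of $\SL_n(\Z)$.

\subsection{Idea of the proof}\label{ssec:idea}
Recall how Weyl \cite{Wey} obtained his character formula for a compact connected
Lie group. The product of an irreducible character with the Weyl denominator is an
integer combination of characters of the torus. The integration formula shows that
its $L^2$ norm is bounded. Since the coefficients are integers, only boundedly many
of them are non-zero.

Over $F$ the roots are not complex characters, so this denominator is not
available. However, a bound at one point $x$ requires much less. We need a virtual
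character of the torus that is not small at $x$ and that vanishes wherever $|D|$ is
smaller than $|D(x)|$. The latter set is covered by $N$ open \emph{subgroups} that
do not contain $x$, because the absolute value is ultrametric. This gives the first
ingredient.

\begin{introtheorem}[\S\ref{sec:den}]\label{thm:den}
Let $J<G$ be a bounded open subgroup and let $x\in J\cap G^{rss}$. There is a
virtual character $\delta$ of $J\cap T_x$ with $|\delta(x)|\ge3^{N/2}$ and with the
following property. For every irreducible unitary representation $\tau$ of $J$,
$$\delta\cdot\chi_\tau|_{J\cap T_x}=\sum_\theta m_\theta\,\theta,
\qquad m_\theta\in\Z,\qquad
\sum_\theta m_\theta^2\le4^N|W|\cdot|D(x)|^{-1},$$
where $\theta$ ranges over the unitary characters of $J\cap T_x$.
\end{introtheorem}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We have
$$3^{N/2}|\chi_\tau(x)|\le\sum_\theta|m_\theta|\le\sum_\theta m_\theta^2
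\le4^N|W|\cdot|D(x)|^{-1},$$
and $4/\sqrt3<3$.
\end{proof}

Now let $(\rho,V)$ be as in Theorem~\ref{thm:cusp}, and let $\cB$ be the reduced
Bruhat--Tits building of $G$. A bounded open subgroup fixes the barycenter of a
facet of $\cB$. By induction in stages, $\rho$ is therefore compactly induced from
the stabilizer of a barycenter. Equivalently,
\begin{equation}\label{eq:dec}
V=\bigoplus_{y\in Y}V_y,\qquad \rho(g)V_y=V_{gy},
\end{equation}
where $Y$ is a $G$-orbit of barycenters. Each $V_y$ is an irreducible unitary
representation of the bounded open subgroup $G_y$. The second ingredient expresses
$\chi_\rho(x)$ through a number of the $V_y$ that is bounded independently of
$\rho$.

\begin{introtheorem}[\S\ref{sec:trunc}]\label{thm:trunc}
There is $C>0$, depending only on $G$, such that the following holds for all $\rho$
as above and all $x\in G^{rss}$. If $x$ is not bounded, then $\chi_\rho(x)=0$. If
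$x$ is bounded, then there is a ball $B_x\subset\cB$ of radius $C(1+\val D(x))$,
independent of $\rho$, such that
$$\chi_\rho(x)=\sum_{y\in Y\cap B_x,\ xy=y}\tr(x\mid V_y).$$
\end{introtheorem}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
We may assume that $x$ is bounded. The building is locally finite and $G$ acts on
it cocompactly. So the number of barycenters in a ball is at most exponential in
the radius. Hence the sum in Theorem~\ref{thm:trunc} has at most
$C'|D(x)|^{-\kappa'}$ terms, with $C',\kappa'$ depending only on $G$. Apply
Theorem~\ref{thm:compact} to each term.
\end{proof}

The cancellation behind Theorem~\ref{thm:trunc} is that of Harish-Chandra
\cite[Theorem 20]{HC70}. In positive characteristic there can be infinitely many
conjugacy classes of maximal tori, and the radius has to be uniform in the torus.
For $\GL_n$ such uniformity is the subject of \cite[Theorem C]{AGKSa}. For a general
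group we obtain it from the building over a splitting field of the torus.

\subsection{Comparison to the characteristic zero case}
In characteristic zero, Fr\k{a}czyk proved that the irreducible characters of a
compact open subgroup are bounded at a regular element, see
\cite[Proposition 3.1]{Szu}. Szumowicz \cite{Szu} deduced a bound for the compactly
induced cuspidal characters of a semisimple group that is independent of the
representation. The idea of passing from compact groups to cuspidal characters is
thus due to her.

Theorems~\ref{thm:compact} and \ref{thm:cusp} hold in all characteristics and give
a polynomial dependence on $x$. The proofs use neither the exponential map nor the
orbit method. Theorem~\ref{thm:arith} depends on the fact that our constant is
independent of the field.

\subsubsection{What is not proved}
One may hope for the exponent $1/2$ in Theorems~\ref{thm:compact}
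and~\ref{thm:cusp}. We do not reach it, and our bounds do not imply local
integrability. We also do not treat non-cuspidal representations of $G$.

The exponent in Theorem~\ref{thm:compact} cannot be less than $1/2$. Indeed, for
odd $p$ the group $\GL_2(\Z/p^m)$ has irreducible principal series representations
of dimension $p^m+p^{m-1}$. The matrix $x=\mathrm{diag}(1+p^m,1)$ acts trivially in
them, and $|D(x)|^{-1/2}=p^m$.

\subsection{Structure of the paper}
In \S\ref{sec:conv} we set up notation and list the facts on buildings that we use.

In \S\ref{sec:den} we prove Theorem~\ref{thm:den}. This section does not use
buildings.

In \S\ref{sec:fix} we locate the fixed points of a regular element, uniformly in
its torus.

In \S\ref{sec:trunc} we prove Theorem~\ref{thm:trunc}.

In \S\ref{sec:arith} we turn to arithmetic groups and prove
Theorem~\ref{thm:arith}.

\section{Conventions and Notation}\label{sec:conv}

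\subsection{Conventions}
\begin{enumerate}
\item Representations are complex. Representations of $G$ and of its closed
subgroups are smooth.
\item Bold letters stand for algebraic groups over $F$, and the corresponding plain
letters for their groups of $F$-points.
\item The valuation $\val$ and the absolute value $|\cdot|$ are the normalized ones
on $F$. We extend them to finite extensions without renormalizing. We fix a
uniformizer $\varpi$ of $F$.
\item The character of an irreducible representation of $G$ is given on $G^{rss}$
by a locally constant function \cite{HC81}. The notation $\chi_\rho(x)$ refers to
this function.
\item In \S\S\ref{sec:fix}--\ref{sec:trunc} the letter $C$ stands for a constant
that depends only on $G$. It may change from line to line.
\end{enumerate}

\subsection{Notation}\label{ssec:not}
Fix a maximal split torus $\bfS<\bfG$, its apartment $\cA\subset\cB$, and a point
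$o\in\cA$. A parabolic or Levi subgroup is \emph{semistandard} if it contains $S$.
There are finitely many of them. Write $A_M<S$ for the maximal split central torus
of a semistandard Levi subgroup $M$.

The quadratic form $\sum_\alpha\langle\alpha,\lambda\rangle^2$ on cocharacters,
with $\alpha$ ranging over the absolute roots, defines a metric $d$ on $\cB$. It
also defines a metric on the building $\cB_E$ over each finite extension $E/F$.
Put $\|g\|=d(go,o)$ for $g\in G$. Let $K$ be the pro-unipotent radical of the
parahoric subgroup attached to $o$. It fixes $o$.

Let $P=MU$ be a semistandard parabolic subgroup with $M\supset S$, and let $P^-$ be
its opposite. We use the following standard facts, see \cite{BT,Tit}.
\begin{enumerate}[(B1)]
\item The set $M\cA$ is closed and convex, and $M$ acts on it cocompactly. In
particular a subgroup of $M$ that is compact modulo $Z$ fixes a point of $M\cA$.
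\item For $a\in S$ and $u\in U$ we have $d(ao,o)\le d(ao,uo)$. Indeed, there is a
$U$-invariant retraction $\cB\to\cA$ that does not increase distances.
\item We have $K=(K\cap U)(K\cap P^-)$, and the Haar measure of $K$ is the product
of Haar measures on the factors. If $a\in A_M$ and $\val\alpha(a)\ge0$ for all roots
$\alpha$ of $S$ in $U$, then $a^{-1}(K\cap P^-)a\subset K$.
\item There is $C_0\ge1$, depending only on $G$, with the following property. If
$u\in U$, $a\in S$ and $\val\alpha(a)\ge C_0(1+\|u\|)$ for all roots $\alpha$ of $S$
in $U$, then $aua^{-1}\in K$.
\item If $E/F$ is finite and Galois, then $\cB$ embeds isometrically and
$G$-equivariantly in the set of Galois-fixed points of $\cB_E$, see
\cite[2.6]{Tit} and \cite{Rou}. The extension may be wildly ramified.
\end{enumerate}
To check (B4), identify the variety $\mathbf U$ with its Lie algebra
$\bfS$-equivariantly. Since $\mathbf U$ is closed in the adjoint group, the
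coordinates of $u$ are polynomials in its matrix entries in a faithful
representation of that group. By the Cartan decomposition their valuations are at
least $-C(1+\|u\|)$. Conjugation by $a$ multiplies each coordinate by some
$\alpha(a)$.

\section{A substitute for the Weyl denominator - Proof of
Theorem~\ref{thm:den}}\label{sec:den}

Fix $J$ and $x$ as in the theorem. Put
$$T=T_x,\qquad \bar J=J/(J\cap Z),\qquad H=(J\cap T)/(J\cap Z).$$
The groups $\bar J$ and $H$ are compact. We give each of them the Haar measure of
mass one. The roots of $T$ and the function $D$ descend to $H$. Since $H$ is
compact, the roots have absolute value $1$ on it.

\begin{lemma}\label{lem:weyl}
For every continuous class function $\varphi\ge0$ on $\bar J$ we have
$$\int_H|D(t)|\,\varphi(t)\,dt\le|W|\int_{\bar J}\varphi(g)\,dg.$$
\end{lemma}

\begin{proof}
Consider the map
$$J/(J\cap T)\times(J\cap T\cap G^{rss})\to J,\qquad(g,t)\mapsto gtg^{-1}.$$
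After translation, its differential is $\Ad(t)^{-1}-1$ on
$\mathfrak g/\mathfrak t$ and the identity on $\mathfrak t$. So, in any
characteristic, it is a local analytic isomorphism with Jacobian $|D(t)|$. Here the
first factor carries the quotient of the Haar measures on $J$ and $J\cap T$.

If $(g,t)$ and $(g',t')$ have the same image, then $g^{-1}g'$ normalizes the torus.
The normalizer of the torus in $J$, taken modulo $J\cap T$, embeds in $W$. Thus
each fiber has at most $|W|$ points.

The same statements hold for the induced map
$\bar J/H\times\{t\in H\mid D(t)\ne0\}\to\bar J$. The quotient measure on
$\bar J/H$ has mass one, so the change of variables formula gives the lemma.
\end{proof}

\begin{lemma}\label{lem:delta}
There is a virtual character $\delta$ of $H$ such that
\begin{enumerate}
\item $|\delta(x)|\ge3^{N/2}$, and
\item $|\delta(t)|^2\le4^N\,|D(t)|/|D(x)|$ for all $t\in H$.
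\end{enumerate}
\end{lemma}

\begin{proof}
Choose a set of positive absolute roots of $T$. For each positive root $\alpha$ put
$$H_\alpha=\{t\in H\mid|\alpha(t)-1|<|\alpha(x)-1|\}.$$
Since $0<|\alpha(x)-1|\le1$, this is an open subgroup of $H$. It does not contain
$x$. So $x$ has some order $e\ge2$ in the finite abelian group $H/H_\alpha$. Choose
a character $\omega_\alpha$ of that group with
$$\omega_\alpha(x)=\exp(2\pi i\lfloor e/2\rfloor/e).$$
Then $|1-\omega_\alpha(x)|\ge\sqrt3$. Define
$$\delta=\prod_{\alpha>0}(1-\omega_\alpha).$$
This satisfies (1), and $|\delta|\le2^N$ everywhere.

If $\delta(t)\ne0$, then $t$ lies in no $H_\alpha$. Since
$|\alpha(t)^{-1}-1|=|\alpha(t)-1|$, we get
$$|D(t)|=\prod_{\alpha>0}|\alpha(t)-1|^2\ge\prod_{\alpha>0}|\alpha(x)-1|^2=|D(x)|.$$
This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:den}]
Take $\delta$ from Lemma~\ref{lem:delta}. The representation $\tau$ is
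finite-dimensional, and its restriction to the abelian group $J\cap T$ is a sum of
unitary characters. So $\delta\chi_\tau=\sum m_\theta\theta$ on $J\cap T$, with
$m_\theta\in\Z$. All the $\theta$ that occur agree on $J\cap Z$ with the central
character of $\tau$. Orthogonality of characters on $H$ therefore gives
$$\sum_\theta m_\theta^2=\int_H|\delta|^2|\chi_\tau|^2.$$
The function $|\chi_\tau|^2$ is the character of the representation
$\tau\otimes\tau^*$ of $\bar J$. By Schur's lemma its integral over $\bar J$ is
$1$. Lemmas~\ref{lem:delta} and \ref{lem:weyl} now give
\[
\int_H|\delta|^2|\chi_\tau|^2\le\frac{4^N}{|D(x)|}\int_H|D|\,|\chi_\tau|^2
\le\frac{4^N|W|}{|D(x)|}.\qedhere
\]
\end{proof}

\section{Fixed points of regular elements}\label{sec:fix}

Let $\bfT$ be a maximal torus of $\bfG$ and let $\bfA$ be its maximal split
subtorus. Put
$$T^b=\{t\in T\mid|\alpha(t)|=1\text{ for all roots }\alpha\}.$$
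This subgroup is open and closed in $T$, and it is compact modulo $Z$.

After conjugation we have $\bfA<\bfS$. Then the centralizer $M$ of $A$ is a
semistandard Levi subgroup, $T<M$, and $A=A_M$. By (B1), after a further
conjugation by an element of $M$, the group $T^b$ fixes a point $z\in\cB$ with
$d(z,o)\le C$. A torus arranged in this way will be called \emph{well placed}.

\begin{lemma}\label{lem:fix}
There is $C_1\ge1$, depending only on $G$, such that for any
\begin{itemize}
\item well placed torus $\bfT$,
\item $x\in T^b\cap G^{rss}$, and
\item $y\in\cB$ with $xy=y$,
\end{itemize}
there is $a\in A$ with $d(y,ao)\le C_1(1+\val D(x))$.
\end{lemma}

\begin{proof}
Put $v=\val D(x)$. Then $0\le\val(\alpha(x)-1)\le v$ for each root $\alpha$. Let
$E/F$ be a finite Galois extension that splits $\bfT$, and let
$\cA_T\subset\cB_E$ be the apartment of $\bfT$. The element $x$ fixes $\cA_T$
pointwise.

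\smallskip\noindent\emph{Step 1. We have $d(y,\cA_T)\le Cv$}
(cf.\ \cite[\S4]{MS}).

Choose positive roots and a Chevalley system $(u_\alpha)$ over $E$, and take the
corresponding origin in $\cA_T$. Write $y=uy_0$ with $y_0\in\cA_T$ and
$u=\prod_{\alpha>0}u_\alpha(c_\alpha)$. Put $w_\alpha=\val c_\alpha+\alpha(y_0)$.

The element $u^{-1}xux^{-1}$ fixes $y_0$. So its $\alpha$-coordinate has valuation
at least $-\alpha(y_0)$. By the commutator relations this coordinate is
$$(\alpha(x)-1)c_\alpha+Q_\alpha.$$
Here $Q_\alpha$ is a combination, with coefficients integral in $E$, of monomials
$c_{\beta_1}\cdots c_{\beta_s}$ with $s\ge2$ and $\beta_1+\dots+\beta_s=\alpha$.

We claim that $w_\alpha\ge-(2\hgt\alpha-1)v$, and argue by induction on the height.
The induction hypothesis gives $\val Q_\alpha+\alpha(y_0)\ge-(2\hgt\alpha-2)v$.
Division by $\alpha(x)-1$ lowers a valuation by at most $v$, which proves the
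claim.

Let $\eta$ be the vector with $\alpha(\eta)=\hgt\alpha$ for all $\alpha>0$. By the
claim, $u$ fixes $y_0+2v\eta$. Hence $d(y,y_0)\le4v|\eta|$, and $|\eta|$ depends
only on the root system.

\smallskip\noindent\emph{Step 2. Descent to $F$.}

Let $y'$ and $z'$ be the points of $\cA_T$ nearest to $y$ and $z$. Step 1 applies
to both $y$ and $z$, so $d(y,y')$ and $d(z,z')$ are at most $Cv$.

The Galois group acts by isometries, preserves $\cA_T$, and fixes $y$ and $z$ by
(B5). Since nearest points are unique, it fixes $y'$ and $z'$. Thus $y'-z'$ lies in
the image of $X_*(\bfA)\otimes\R$. The group $A$ acts on $\cA_T$ through a full
lattice of translations in this image, and there are finitely many possibilities
for $A$. So $d(y',az')\le C$ for some $a\in A$. Finally,
\[
d(y,ao)\le d(y,y')+d(y',az')+d(z',z)+d(z,o)\le C(1+v).\qedhere
\]
\end{proof}

\section{A finite formula for the character - Proof of
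Theorem~\ref{thm:trunc}}\label{sec:trunc}

By Lemma~\ref{lem:fix}, a distant fixed point of $x$ is close to $ao$ for a large
$a\in A$. We first find a parabolic subgroup adapted to $a$. We then show that the
sum over the $K$-orbit of such a point contains a complete integral over the
unipotent radical, and so vanishes.

\subsection{Large elements of a split torus}

\begin{lemma}\label{lem:gap}
For every $L\ge1$ there is $L'$, depending only on $L$ and $G$, with the following
property. Let $M$ be a semistandard Levi subgroup, let $r\ge1$, and let $a\in A_M$
satisfy $\|a\|>L'r$. Then there are
\begin{itemize}
\item a proper parabolic subgroup $P=M'U$ with $M'\supset M$, and
\item a factorization $a=a'a''$ with $a'\in A_{M'}$ and $a''\in A_M$,
\end{itemize}
such that $\val\alpha(a')\ge L(r+\|a''\|)$ for every root $\alpha$ of $S$ in $U$.
\end{lemma}

\begin{proof}
Choose a parabolic subgroup with Levi factor $M$ whose simple roots
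$\beta_1,\dots,\beta_k$ on $A_M$ satisfy $b_i:=\val\beta_i(a)\ge0$. Order them so
that $b_1\ge\dots\ge b_k$, and put $b_{k+1}=0$. On $A_M$ the function $\|\cdot\|$
is comparable to $\max_i|\val\beta_i(\cdot)|$. Fix an integer $m\ge1$ and
cocharacters $\lambda_i$ of $A_M$ with
$\langle\beta_j,\lambda_i\rangle=m\delta_{ij}$. These data range over a finite set
that depends only on $G$.

Let $h\ge1$ be a constant to be chosen. If $b_j<h(r+b_{j+1})$ for all $j$, then
$b_1\le kh^kr$. This is impossible when $L'$ is large in terms of $h$. So there is
$j$ with $b_j\ge h(r+b_{j+1})$. Put
$$a'=\prod_{i\le j}\lambda_i(\varpi)^{\lfloor b_i/m\rfloor},\qquad a''=a/a'.$$
Let $P=M'U$ be the parabolic subgroup defined by $\lambda_1+\dots+\lambda_j$. Then
$a'\in A_{M'}$ and $\|a''\|\le C(m+b_{j+1})$.

A root $\alpha$ in $U$ restricts to a non-negative integer combination of the
$\beta_i$ that involves some $\beta_i$ with $i\le j$. Hence
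$$\val\alpha(a')\ge b_j-m\ge h(r+b_{j+1})-m.$$
For $h$ large in terms of $L$ and $G$, this is at least $L(r+\|a''\|)$.
\end{proof}

\subsection{Vanishing on distant orbits}
Let $\rho$ be decomposed as in \eqref{eq:dec}. For $y\in Y$ and $g\in G$ put
$\chi_y(g)=\tr(g\mid V_y)$ if $gy=y$, and $\chi_y(g)=0$ otherwise. Then
$\chi_{hy}(g)=\chi_y(h^{-1}gh)$.

The function $\chi_y$ is a finite sum of matrix coefficients of the cuspidal
representation $\rho$. Therefore
\begin{equation}\label{eq:cusp}
\int_U\chi_y(gu)\,du=0
\end{equation}
for all $g\in G$, whenever $U$ is the unipotent radical of a proper parabolic
subgroup.

For a $K$-orbit $O\subset Y$ put $s_O=\sum_{y\in O}\chi_y$. This is a finite sum,
invariant under conjugation by $K$. All points of $O$ have the same distance
$d(O,o)$ from $o$.

\begin{prop}\label{prop:van}
There is $C_2$, depending only on $G$, such that for any
\begin{itemize}
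\item well placed torus $\bfT$,
\item $x\in T^b\cap G^{rss}$, and
\item $K$-orbit $O\subset Y$ with $d(O,o)>C_2(1+\val D(x))$,
\end{itemize}
we have $s_O(x)=0$.
\end{prop}

\begin{proof}
Let $L=5C_0$, with $C_0$ from (B4), and let $L'$ be given by Lemma~\ref{lem:gap}.
Take $C_2=(L'+1)C_1$ and put $r=C_1(1+\val D(x))$. We may assume that $x$ fixes
some $y\in O$, since otherwise all terms of $s_O(x)$ vanish.

\smallskip\noindent\emph{Step 1. Reduction to a unipotent integral.}

By Lemma~\ref{lem:fix} there is $a\in A$ with $d(y,ao)\le r$. Then $\|a\|>L'r$.
Take $P=M'U$ and $a=a'a''$ from Lemma~\ref{lem:gap}, and put
$$R=r+\|a''\|,\qquad U'=a'^{-1}(K\cap U)a'.$$
We have $d(a'^{-1}y,o)\le R$. For $p\in K\cap P^-$ put
$$y_p=a'^{-1}py=(a'^{-1}pa')\,a'^{-1}y.$$
By (B3) the element $a'^{-1}pa'$ fixes $o$, so $d(y_p,o)\le R$.

Again by (B3), the number $s_O(x)$ is a multiple of
$$\int_{K\cap P^-}\int_{K\cap U}\chi_{upy}(x)\,du\,dp.$$
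Now $upy=a'(a'^{-1}ua')y_p$, and $a'$ commutes with $x$. So it suffices to show,
for each $p$, that
\begin{equation}\label{eq:goal}
\int_{U'}\chi_{uy_p}(x)\,du=0.
\end{equation}

\smallskip\noindent\emph{Step 2. The integrand in \eqref{eq:goal} vanishes on
$U\smallsetminus U'$.}

Suppose that $u\in U$ and that $x$ fixes $uy_p$. By Lemma~\ref{lem:fix} there is
$a_1\in A$ with $d(uy_p,a_1o)\le r$. Hence $d(uo,a_1o)\le2R$. By (B2) also
$d(o,a_1o)\le2R$, and so $\|u\|\le4R$. For each root $\alpha$ in $U$ we get
$$\val\alpha(a')\ge5C_0R\ge C_0(1+\|u\|).$$
By (B4), $a'ua'^{-1}\in K$. That is, $u\in U'$.

\smallskip\noindent\emph{Step 3. The integral over $U$ vanishes.}

The element $x$ lies in $M'$ and is regular. So $u\mapsto x^{-1}u^{-1}xu$ is a
homeomorphism of $U$ that multiplies the Haar measure by a constant. Indeed, $U$
has an $M'$-stable central filtration with vector group quotients, and the map
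induces an invertible linear map on each quotient. By Step 2, the integral in
\eqref{eq:goal} equals
$$\int_U\chi_{y_p}(u^{-1}xu)\,du=\mathrm{const}\cdot\int_U\chi_{y_p}(xu)\,du.$$
This is zero by \eqref{eq:cusp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trunc}}
Let $f\in C_c^\infty(G)$. The image of $\rho(f)$ is finite-dimensional, so it lies
in the sum of finitely many $V_y$. Computing the trace from the diagonal blocks, we
get
\begin{equation}\label{eq:trace}
\tr\rho(f)=\sum_{y\in Y}\int_Gf\chi_y=\sum_O\int_Gf\,s_O,
\end{equation}
with finitely many non-zero terms.

Let $x\in G^{rss}$. Conjugating $x$, we may assume that $T=T_x$ is well placed. Let
$X$ be an open neighborhood of $x$ in $T$ on which $\val D$ is constant, and which
lies either in $T^b$ or in its complement. The set $X^K$ of all $K$-conjugates of
elements of $X$ is open in $G$, by the computation of the differential in
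Lemma~\ref{lem:weyl}.

Suppose that $x$ is not bounded. Then no element of $X^K$ fixes a point of $\cB$.
By \eqref{eq:trace}, the character vanishes on $X^K$.

Suppose that $x$ is bounded. Let $B_x$ be the closed ball around $o$ of radius
$C_2(1+\val D(x))$. By Proposition~\ref{prop:van}, the function $s_O$ vanishes on
$X^K$ for every orbit $O$ outside $B_x$. So by \eqref{eq:trace} the character is
given on $X^K$ by the locally constant function $\sum_{y\in Y\cap B_x}\chi_y$.
Evaluating at $x$ proves the theorem. \qed

\section{Arithmetic groups - Proof of Theorem~\ref{thm:arith}}\label{sec:arith}

\subsection{The upper bound}
Let $k$ be a global field. Fix a finite non-empty set of places containing the
Archimedean ones, and let $R\subset k$ be the ring of elements integral outside
this set. In this section $\bfG$ is a simply connected Chevalley group scheme.

\begin{prop}\label{prop:global}
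There is $c>0$, depending only on $k$ and $\bfG$, such that for any
\begin{itemize}
\item $\gamma\in\bfG(R)$ with $D(\gamma)\ne0$,
\item non-zero ideal $I\subset R$, and
\item irreducible character $\chi$ of $\bfG(R/I)$,
\end{itemize}
we have, with $d=\chi(1)+2$,
$$|\chi(\gamma)|\le\#\bigl(R/D(\gamma)R\bigr)\cdot d^{\,c/\log\log d}.$$
\end{prop}

\begin{proof}
By the Chinese remainder theorem and the smoothness of $\bfG$, the character $\chi$
is a product of irreducible characters $\chi_v$ of the groups $\bfG(O_v)$, where
$O_v$ ranges over completions of $R$. Let $s$ be the number of non-trivial
$\chi_v$. The numbers $|D(\gamma)|_v^{-1}$ are at least $1$, and their product over
all primes of $R$ is $\#(R/D(\gamma)R)$. So Theorem~\ref{thm:compact} gives
$$|\chi(\gamma)|\le(3^N|W|)^s\cdot\#\bigl(R/D(\gamma)R\bigr).$$
It remains to show that $s=O(\log d/\log\log d)$.

Let $\chi_v$ be non-trivial, and let $q_v$ be the size of the residue field. The
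root subgroups generate $\bfG(O_v)$. So the restriction of $\chi_v$ to some root
subgroup $U_\alpha\cong O_v$ contains a non-trivial character $\psi$. Conjugating
by $\alpha^\vee(t)$, we see that it contains $\psi(t^2\,\cdot\,)$ for all
$t\in O_v^\times$. If $\psi(t^2\,\cdot\,)=\psi$, then $t^2-1$ is not a unit. Hence
$$\chi_v(1)\ge\max\bigl(1,(q_v-1)/2\bigr)\ge q_v/3.$$

There is $b$, depending only on $k$, such that for every $X$ at most $bX$ places
satisfy $q_v\le X$. Therefore $\chi(1)\ge s!/(3b)^s$. This gives the required bound
on $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}(1)]
For $n\ge3$, every finite-dimensional irreducible unitary representation of
$\SL_n(\Z)$ factors through some $\SL_n(\Z/m)$, see \cite{BMS} or
\cite[Theorem 3]{Bek}. Also $D(\gamma)=\pm\disc(\gamma)$. So
Proposition~\ref{prop:global} applies.
\end{proof}

\subsection{The lower bounds}
Call a prime $p$ \emph{split} if the characteristic polynomial of $\gamma$ is a
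product of linear factors over $\Z_p$. By Chebotarev's theorem the split primes
have positive density. Recall that $\SL_n(\Z)$ maps onto each $\SL_n(\Z/m)$.

\begin{proof}[Proof of Theorem~\ref{thm:arith}(2)]
Let $p$ be a split prime that does not divide $\disc(\gamma)$. In $\SL_n(\F_p)$ the
matrix $\gamma$ is conjugate to a diagonal matrix $t$ with distinct entries. Let
$\theta$ be a character of the diagonal torus. The corresponding principal series
character takes the value $\sum_{w\in W}\theta(t^w)$ at $\gamma$.

The $n!$ elements $t^w$ are distinct. So the square of the absolute value of this
sum has mean $n!$ over $\theta$. It never exceeds $n!^2$, and the proportion of
$\theta$ with a non-trivial stabilizer in $W$ is $O(1/p)$. Thus, for large $p$,
some $\theta$ with trivial stabilizer gives a sum of absolute value at least $2$.
Its principal series is irreducible, of dimension between $p$ and $p^{n^2}$.

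Let $\pi$ be the tensor product of these representations over the first $s$ such
primes. It is irreducible, $|\tr\pi(\gamma)|\ge2^s$, and
$s\le\log d=O(s\log s)$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}(3)]
Let $p$ be a split prime and let $\lambda\in\Z_p$ be a repeated eigenvalue. There
is a basis $e_1,\dots,e_n$ of $\Z_p^n$ with $\gamma e_1=\lambda e_1$ and
$\gamma e_2=\lambda e_2+be_1$ for some $b\in\Z_p$. For each $z\in\Z/p$ we have
$$\gamma(e_1+pze_2)\equiv(\lambda+pzb)(e_1+pze_2)\pmod{p^2}.$$
So $\gamma$ fixes at least $p$ points of $\mathbb P^{n-1}(\Z/p^2)$.

The group $\SL_n(\Z/p^2)$ has three orbits on pairs of such points: equal points,
distinct points that agree modulo $p$, and points that differ modulo $p$. Hence the
permutation representation is a sum of three irreducible representations. One of
them, $\pi$, satisfies $|\tr\pi(\gamma)|\ge p/3$. Since $d\le4p^{2n-2}$, we get
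$|\tr\pi(\gamma)|\ge\frac16\,d^{1/(2n-2)}$. Finally $d\ge p/3$ tends to infinity
with $p$.
\end{proof}

\end{document}
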